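\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}{Remark}
\newtheorem{conjecture}{Conjecture}

\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\HC}{\mathbf{H}^n_{\mathbf{C}}}
\newcommand{\inner}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\Vert #1\Vert}

\begin{document}

\title{Convex ends and geometric finiteness\\ of complex hyperbolic Kleinian groups}
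\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that a discrete subgroup of $\PU(n,1)$, $n\geq 2$, is geometrically finite and has connected domain of discontinuity as soon as the thick part of its quotient has one convex end. This was conjectured by M.~Kapovich. It extends a theorem of Burns to complex dimension two and to ends that meet cusps. The main step is a linear isoperimetric inequality: the volume of the unit neighborhood of the convex core is at most $\frac{n+3}{n-1}$ times the area of any one of its boundary components. We also show that a complete K\"ahler manifold of dimension at least two with compact, strictly pseudoconvex boundary has finite volume, and that closed uniformizable spherical CR $3$--manifolds are embeddable and tight.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

Let $X$ be a Hadamard manifold of pinched negative curvature and $\Ga$ a non-elementary discrete group of isometries, with quotient $M=X/\Ga$. The ideal boundary $\pa X$ is the disjoint union of the limit set $\La$ and the domain of discontinuity $\Om$. The \textbf{convex core} of $M$ is the quotient of the closed convex hull of $\La$. The group $\Ga$ is \textbf{geometrically finite} if the unit neighborhood of the convex core has finite volume and the finite subgroups of $\Ga$ have bounded order; see Bowditch \cite{Bow95} for equivalent definitions. A basic problem is to decide what the ideal boundary $\Om/\Ga$ says about the rest of $M$.

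In real hyperbolic $3$--space, compactness of $\Om/\Ga$ gives no bound on the core. Singly degenerate surface groups \cite{Bers} have compact $\Om/\Ga$ and cores of infinite volume. Quasi-Fuchsian groups of a fixed genus have cores of arbitrarily large volume, and their domains of discontinuity are disconnected.

\subsubsection{Complex hyperbolic Kleinian groups}

Complex hyperbolic space $\HC$ with $n\geq 2$ is more rigid. If $\Ga<\PU(n,1)$ is torsion-free and convex cocompact, then $\Om/\Ga$ is connected by the work of Kohn--Rossi \cite{KR}. Burns discovered that for $n\geq 3$ a single compact component of $\Om/\Ga$ controls all of $M$. The published proof is due to Napier--Ramachandran.

\begin{thm}[Burns; see \cite{NR98}]\label{thm:burns}
Let $n\geq 3$ and let $\Ga<\PU(n,1)$ be discrete and torsion-free. If $\Om/\Ga$ has a compact component, then $\Om/\Ga$ is connected and $\Ga$ is geometrically finite.
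\end{thm}

The hypothesis $n\geq3$ reflects a familiar difficulty: a compact, strictly pseudoconvex CR manifold of dimension three need not bound a complex space \cite{Rossi}. For $n=2$, Ramachandran obtained the conclusion under the further assumption that the injectivity radius of $M$ is bounded below; his proof appears in an appendix to Kapovich's survey \cite{Kap}. The survey leaves the general two-dimensional case open, and proposes a statement in all dimensions in which the ideal boundary may have cusps.

To state it, fix $\eps>0$ smaller than the Margulis constant of $X$. For $x\in X$, let $\Ga_\eps(x)$ be the group generated by the $\ga\in\Ga$ with $d(x,\ga x)<\eps$. The \textbf{thick part} $M_{\geq\eps}$ is the image in $M$ of the set where $\Ga_\eps(x)$ is finite.

\begin{definition}
The thick part has a \textbf{convex end} if, for some compact $K\subset M$, there is an unbounded component of $M_{\geq\eps}\setminus K$ that is disjoint from the convex core.
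\end{definition}

Every compact component of $\Om/\Ga$ gives such an end.

\begin{conjecture}[Kapovich \cite{Kap}]\label{conj}
Let $n\geq 2$ and let $\Ga<\PU(n,1)$ be discrete. If $M_{\geq\eps}$ has a convex end, then $\Ga$ is geometrically finite and $\Om$ is connected.
\end{conjecture}

Both conclusions hold for all elementary groups, so only non-elementary groups are at issue.

\subsubsection{Spherical CR manifolds}

A spherical CR manifold is \textbf{uniformizable} if it has the form $\Om_0/\Ga$, where $\Om_0\subset\pa\HC$ is a connected open set on which $\Ga<\PU(n,1)$ acts freely and properly discontinuously. There are many closed examples in dimension three, including hyperbolic $3$--manifolds \cite{Schwartz}. Each lies at the ideal boundary of one end of a complex hyperbolic surface, but the definition places no condition on the other ends. The case $n=2$ of Conjecture \ref{conj} supplies the missing information.

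\subsection{Main results}

We prove Conjecture \ref{conj}. For torsion-free groups the proof also works in variable curvature. Throughout, $n$ is the complex dimension, and $\HC$ has sectional curvatures in $[-4,-1]$.

\begin{thm}\label{thm:main}
Let $X$ be a K\"ahler Hadamard manifold of pinched negative curvature with $n\geq 2$, and let $\Ga$ be a non-elementary discrete group of holomorphic isometries. Assume that $X=\HC$ or that $\Ga$ is torsion-free. If $M_{\geq\eps}$ has a convex end, then $\Ga$ is geometrically finite and $\Om$ is connected.
\end{thm}

In particular, Theorem \ref{thm:burns} holds for $n=2$. We do not assume that $\Ga$ is finitely generated.

\subsubsection{Volume bounds}

Theorem \ref{thm:main} rests on an inequality that needs no lower curvature bound. Given a non-empty closed convex set $C\subset X$, we call a component $E$ of $X\setminus C$ a \textbf{funnel}. Its \textbf{collar} and its \textbf{cross sections} are
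\[ E_1=\{x\in E: d(x,C)\leq 1\},\qquad \Sigma_t=\{x\in E: d(x,C)=t\}. \]

\begin{thm}\label{thm:volume}
Let $X$ be a K\"ahler Hadamard manifold with $n\geq 2$ and sectional curvatures at most $-1$. Let $\Ga$ be a discrete group of holomorphic isometries preserving a non-empty closed convex set $C$, and let $E$ be a funnel with stabilizer $\Ga_E$. If $\vol(E_1/\Ga_E)<\infty$, then $E$ is the only funnel and
\[ \vol(C/\Ga)\leq \frac{4}{n-1}\vol(E_1/\Ga)\leq\frac{4}{n-1}\area(\Sigma_1/\Ga). \]
\end{thm}

Take $C$ to be the convex hull of $\La$. If one boundary component of the unit neighborhood of the convex core has finite area $A$, then it is the whole boundary, and the neighborhood has volume at most $\frac{n+3}{n-1}A$.

The same method gives a result with no curvature hypothesis at all.

\begin{thm}\label{thm:kahler}
Let $W$ be a connected K\"ahler manifold with $n\geq2$ and with non-empty, smooth, compact, strictly pseudoconvex boundary. If $W$ is complete as a metric space, then $W$ has finite volume.
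\end{thm}

\begin{remark}
All three theorems fail for $n=1$, as one sees from a hyperbolic surface of infinite genus with one funnel.
\end{remark}

The closest earlier inequality known to us is due to X.~Wang \cite{Wang}. He used a K\"ahler version of Reilly's formula to bound the volume of a \emph{compact} domain in terms of the area and the Hermitian mean curvature of its boundary. In our setting the difficulty is that nothing is known about the region behind the boundary. The usual approach to such a region, developed by Gromov \cite{Gromov}, Li \cite{Li} and Napier--Ramachandran \cite{NR95}, is to construct a pluriharmonic function that separates ends. For parabolic ends this calls for an extra hypothesis such as bounded geometry. We instead show, by duality, that a function equal to $1$ on the whole unknown region is square integrable (Theorem \ref{thm:poincare}). The estimate that we dualize is twisted by a bounded plurisubharmonic function, a device familiar from Donnelly--Fefferman \cite{DF} and Ohsawa--Takegoshi \cite{OT}.

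\subsubsection{Fillings of spherical CR manifolds}

\begin{cor}\label{cor:CR}
Let $\Om_0/\Ga$ be a closed uniformizable spherical CR $3$--manifold. Then $\Ga$ is geometrically finite and $\Om_0=\Om$. Moreover, $\Om_0/\Ga$ is the strictly pseudoconvex boundary of a compact complex surface. Hence it has a CR embedding in some $\mathbf{C}^N$, and its contact structure is tight.
\end{cor}

\subsection{Some final questions}

Corlette \cite{Corlette} proved a gap theorem for the critical exponents of groups acting on quaternionic hyperbolic spaces. By Theorem \ref{thm:volume}, the unit neighborhood of a complex hyperbolic convex core of a geometrically finite non-lattice never has small boundary relative to its volume. We have no such bound for arbitrary subsets of the core, so the following well-known question is not answered here.

\begin{ques}
Let $n\geq 2$. Are the critical exponents of the convex cocompact, non-lattice subgroups of $\PU(n,1)$ bounded away from $2n$?
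\end{ques}

We have not tried to optimize our constant.

\begin{ques}
For $X=\HC$, what is the supremum of $\vol(C/\Ga)/\area(\Sigma_1/\Ga)$ in Theorem \ref{thm:volume}?
\end{ques}

\section{A Poincar\'e inequality on K\"ahler manifolds}\label{sec:poincare}

\subsection{Setup}

In this section $(X,g,J)$ is any complete, connected K\"ahler manifold with $n\geq2$. The group $\Ga$ is a discrete, possibly trivial, group of holomorphic isometries, and $M=X/\Ga$. Functions and tensors on $M$ are $\Ga$--invariant objects on $X$. Integrals and $L^2$--norms $\norm{\cdot}$ are taken over $M$. The divergence theorem holds for compactly supported Lipschitz vector fields on $M$, also when $\Ga$ has torsion. By completeness there are compactly supported Lipschitz functions $\chi_j\colon M\to[0,1]$ that increase to $1$ and satisfy $|\nabla\chi_j|\leq 1/j$.

For a real function $u$ we write $\Delta u=\tr\nabla^2u$ and set
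\[ L_u=\tfrac12\big(\nabla^2u+\nabla^2u(J\cdot,J\cdot)\big),\qquad P_u=\tfrac12(\Delta u)\,g-L_u. \]
The \textbf{Levi form} $L_u$ is the real symmetric form associated with $\pa\bar\pa u$, so it does not depend on the K\"ahler metric. The function $u$ is \textbf{plurisubharmonic} if $L_u\geq0$. We need three properties of $P_u$.

\begin{itemize}
\item[(P1)] \emph{If $u$ is smooth, then $P_u$ is divergence free.} At the center of holomorphic normal coordinates this is the identity $\sum_j\pa_{\bar j}u_{j\bar k}=\pa_{\bar k}\sum_j u_{j\bar j}$.
\item[(P2)] \emph{The expression $\inner{P_u,\nabla^2v}=\frac12\Delta u\,\Delta v-\inner{L_u,L_v}$ is symmetric in $u$ and $v$.} The formula holds because $P_u$ is $J$--invariant.
\item[(P3)] \emph{If $L_u\geq0$ then $P_u\geq0$, and if $L_u>0$ then $P_u>0$.} Indeed, a $J$--invariant symmetric form $L$ has eigenvalues $\lambda_1,\dots,\lambda_n$ on $n$ orthogonal complex lines. On the $j$-th line, $\frac12(\tr L)g-L$ has eigenvalue $\sum_{i\neq j}\lambda_i$. This sum is non-empty since $n\geq2$.
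\end{itemize}

For the rest of the section we fix a function $\psi$ on $M$ of class $C^{1,1}_{\mathrm{loc}}$ such that
\begin{equation}\label{eq:psi}
-1\leq\psi\leq0,\qquad L_\psi\geq0\ \text{a.e.},\qquad L_\psi>0\ \text{a.e.\ on some non-empty open set}.
\end{equation}
The function $\psi$ is allowed to be constant on a large part of $M$.

\subsection{The basic estimate}

\begin{lemma}\label{lem:basic}
For every $v\in C_c^\infty(M)$,
\[ \int P_\psi(\nabla v,\nabla v)\leq\frac12\int(\Delta v)^2. \]
\end{lemma}

\begin{proof}
For a smooth function $f$, properties (P1) and (P2) give
\begin{align*}
\int P_f(\nabla v,\nabla v)&=-\int v\inner{P_f,\nabla^2v}=-\int v\inner{P_v,\nabla^2f}\\
&=\int P_v(\nabla v,\nabla f)=-\int f\inner{P_v,\nabla^2v}.
\end{align*}
The first and last expressions are continuous in $f\in W^{2,2}_{\mathrm{loc}}$, so they also agree for $f=\psi$. Thus
\[ \int P_\psi(\nabla v,\nabla v)=\int(-\psi)\Big(\frac12(\Delta v)^2-|L_v|^2\Big). \]
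The lemma follows since $0\leq-\psi\leq1$.
\end{proof}

\subsection{Harmonic functions of finite energy}

The first step in the next proof is the observation of Gromov \cite{Gromov} and Li \cite{Li} that harmonic functions of finite energy are pluriharmonic.

\begin{lemma}\label{lem:harmonic}
A harmonic function $h$ on $M$ with $\norm{\nabla h}<\infty$ is constant.
\end{lemma}

\begin{proof}
We have $P_h=-L_h$, so (P1) and (P2) give
\[ \int\chi_j^2|L_h|^2=-\int\chi_j^2\inner{P_h,\nabla^2h}=2\int\chi_jP_h(\nabla\chi_j,\nabla h)\leq\frac2j\norm{\chi_jL_h}\,\norm{\nabla h}. \]
Letting $j\to\infty$, we find that $L_h=0$.

It follows that $h^2/2$ is plurisubharmonic. The tensor $S=P_{h^2/2}$ is divergence free and satisfies $0\leq S\leq\frac12|\nabla h|^2g$. By (P2) and $L_h=0$,
\[ \inner{S,\nabla^2\psi}=\inner{P_\psi,\,dh\otimes dh+h\nabla^2h}=P_\psi(\nabla h,\nabla h)\geq0. \]
Put $f=2+\psi$, so that $1\leq f\leq2$. Integrating by parts and completing the square,
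\begin{align*}
\int\chi_j^2f\,P_\psi(\nabla h,\nabla h)&=-\int\chi_j^2S(\nabla f,\nabla f)-2\int\chi_jf\,S(\nabla\chi_j,\nabla f)\\
&\leq\int f^2S(\nabla\chi_j,\nabla\chi_j)\leq\frac{2}{j^2}\norm{\nabla h}^2.
\end{align*}
Hence $P_\psi(\nabla h,\nabla h)=0$ almost everywhere. By \eqref{eq:psi} and (P3), $\nabla h$ vanishes on a non-empty open set. A pluriharmonic function is real analytic, so $h$ is constant.
\end{proof}

\subsection{The inequality}

\begin{thm}\label{thm:poincare}
Let $\psi$ satisfy \eqref{eq:psi}. Let $\phi$ be a locally Lipschitz function on $M$ with $\norm{\nabla\phi}<\infty$, and suppose that
\[ d\phi\otimes d\phi\leq b^2P_\psi\quad\text{a.e.} \]
for some non-negative $b\in L^2(M)$. Then there is a constant $c$ such that
\[ \int(\phi-c)^2\leq\frac12\int b^2. \]
\end{thm}

Note that the integral on the left carries no weight, even where $\psi$ is constant.

\begin{proof}
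For $v\in C_c^\infty(M)$, the Cauchy--Schwarz inequality and Lemma \ref{lem:basic} give
\[ \Big|\int\phi\,\Delta v\Big|=\Big|\int d\phi(\nabla v)\Big|\leq\int b\,P_\psi(\nabla v,\nabla v)^{1/2}\leq\frac{1}{\sqrt2}\norm{b}\,\norm{\Delta v}. \]
So integration against $\phi$ is a bounded functional on the subspace $\Delta C_c^\infty(M)$ of $L^2(M)$. By the Riesz representation theorem, there is $u\in L^2(M)$ with $\norm{u}^2\leq\frac12\norm{b}^2$ and
\[ \int(\phi-u)\,\Delta v=0\qquad\text{for all }v\in C_c^\infty(M). \]
Taking for $v$ the sum of the $\Ga$--translates of a test function on $X$, we see that $h=\phi-u$ is weakly harmonic on $X$. It is therefore smooth, and $u$ is locally Lipschitz.

Test the equation $\Delta h=0$ against $\chi_j^2u$. Since $\nabla u=\nabla\phi-\nabla h$, we get
\[ \int\chi_j^2|\nabla h|^2=\int\chi_j^2\inner{\nabla h,\nabla\phi}+2\int\chi_ju\inner{\nabla h,\nabla\chi_j}. \]
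Hence $\norm{\chi_j\nabla h}\leq\norm{\nabla\phi}+\frac2j\norm{u}$, and $h$ has finite energy. By Lemma \ref{lem:harmonic}, $h$ is a constant $c$, and $\phi-c=u$.
\end{proof}

\subsection{A first application}

\begin{proof}[Proof of Theorem \ref{thm:kahler}]
Choose a defining function $\rho$ for $\pa W$ that is strictly plurisubharmonic near $\pa W$. Rescale it so that it is strictly plurisubharmonic on a compact collar $\{-1\leq\rho\leq0\}$ of the boundary, and set $\rho=-1$ off this collar. We only use functions of $\rho$ that are constant near $-1$.

Let $\theta$ be a smooth, convex, non-decreasing function on $[-1,0)$ that vanishes near $-1$ and satisfies $\theta''(t)\geq t^{-2}$ near $0$. Then $g'=g+L_{\theta\circ\rho}\geq g$ is a K\"ahler metric on the interior of $W$. Near $\pa W$ it dominates $g+\frac12\rho^{-2}d\rho\otimes d\rho$. Hence $g'$ is complete, and $\{\rho>-1/4\}$ has infinite $g'$--volume.

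Let $\beta\colon[-1,0]\to[-1,0]$ be smooth, convex and equal to $-1$ near $-1$, with $\beta'>0$ on $[-1/2,0]$. Then $\psi=\beta\circ\rho$ satisfies \eqref{eq:psi}. Let $\phi$ be a smooth function equal to $1$ on $\{\rho\leq-1/2\}$ and to $0$ on $\{\rho\geq-1/4\}$. The support of $d\phi$ is compact and $P_\psi>0$ on it, so Theorem \ref{thm:poincare} applies to $g'$. Thus $\phi-c$ is square integrable for some $c$. Since $\phi$ vanishes on a set of infinite volume, $c=0$. So $\{\rho\leq-1/2\}$ has finite volume for $g'$, and hence for $g$.
\end{proof}

\section{Proof of Theorem \ref{thm:volume}: The volume bound}\label{sec:volume}

Let $X$, $\Ga$ and $C$ be as in the theorem. Write $r=d(\cdot,C)$ and let $\pi\colon X\to C$ be the nearest point projection. The function $r^2$ is of class $C^{1,1}_{\mathrm{loc}}$, because its gradient at $x$ is $-2\exp_x^{-1}\pi(x)$ and $\pi$ is $1$--Lipschitz. We begin with two standard facts.

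\begin{lemma}\label{lem:hessian}
Almost everywhere on $X\setminus C$ we have $\nabla^2r\geq\tanh r\,(g-dr\otimes dr)$.
\end{lemma}

\begin{proof}
Let $x\notin C$ be a point at which $\nabla r$ is differentiable. Let $z=\pi(x)$, let $\nu\in T_zX$ point toward $x$, and put $H=\exp_z(\nu^\perp)$. The set $C$ lies in the closure of the side of $H$ that does not contain $x$. So $r\geq r_H:=d(\cdot,H)$ near $x$.

For $y\in H$ we have $d(x,y)^2\geq d(x,z)^2+d(z,y)^2$. Thus $z$ is the unique point of $H$ nearest to $x$, and the minimum is non-degenerate. Therefore $r_H$ is smooth near $x$ and $r_H(x)=r(x)$, which gives $\nabla^2r\geq\nabla^2r_H$ at $x$. The second fundamental form of $H$ vanishes at $z$, so Riccati comparison along $[z,x]$ gives the stated bound for $\nabla^2r_H$ at $x$.
\end{proof}

\begin{lemma}\label{lem:funnel}
Let $E$ be any funnel and $G$ any subgroup of $\Ga_E$. Then $\vol(E_1/G)\leq\area(\Sigma_1/G)$, and $(E\setminus E_1)/G$ has infinite volume.
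\end{lemma}

\begin{proof}
For $0<s<t$, the nearest point projection to the convex set $\{r\leq s\}$ is $1$--Lipschitz and equivariant, and it maps $\Sigma_t$ onto $\Sigma_s$. So $\area(\Sigma_t/G)$ is a positive, non-decreasing function of $t$. Both claims follow from the coarea formula.
\end{proof}

We now fix the funnel $E$ of the theorem and apply \S\ref{sec:poincare} to the quotient $X/\Ga_E$. Define
\[ \psi=-\sech r\ \text{ on }E,\qquad \psi=-1\ \text{ on }X\setminus E. \]
The function $\sech r$ is a smooth function of $r^2$. On $\pa E\subset C$ it equals $1$ and has zero gradient. Hence $\psi$ is of class $C^{1,1}_{\mathrm{loc}}$, and $\nabla^2\psi=0$ almost everywhere on $X\setminus E$.

Put $w=\sinh^2r/\cosh^3r$. Almost everywhere on $E$, Lemma \ref{lem:hessian} gives
\[ \nabla^2\psi\geq(\sech^3r-w)\,dr\otimes dr+w\,(g-dr\otimes dr). \]
Let $\Pi$ be the complex line spanned by $\nabla r$, and split $g=g_\Pi+g_{\Pi^\perp}$. Taking $J$--invariant parts, we obtain
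\[ L_\psi\geq\tfrac12\sech^3r\;g_\Pi+w\,g_{\Pi^\perp}>0. \]
So $\psi$ satisfies \eqref{eq:psi}. The linear map $L\mapsto\frac12(\tr L)g-L$ preserves the order of $J$--invariant forms, by (P3). Therefore, almost everywhere on $E$,
\begin{equation}\label{eq:P}
P_\psi\geq(n-1)\,w\,g_\Pi\geq(n-1)\,w\,dr\otimes dr.
\end{equation}

Let $a=1-(\cosh1)^{-1/2}$, and note that $a>0.19$. Define a $\Ga_E$--invariant Lipschitz function by
\[ \phi=\begin{cases}1&\text{on }X\setminus E,\\[2pt] a^{-1}\big((\cosh r)^{-1/2}-(\cosh1)^{-1/2}\big)&\text{on }E_1,\\[2pt] 0&\text{on }E\setminus E_1.\end{cases} \]
Then $d\phi\otimes d\phi=\frac{w}{4a^2}\,dr\otimes dr$ almost everywhere on $E_1$, and $d\phi=0$ almost everywhere off $E_1$. Since $E_1/\Ga_E$ has finite volume, $\phi$ has finite energy. By \eqref{eq:P}, Theorem \ref{thm:poincare} applies with
\[ b^2=\frac{1}{4a^2(n-1)}\,\mathbf{1}_{E_1}. \]
By Lemma \ref{lem:funnel}, $\phi$ vanishes on a set of infinite volume, so the constant $c$ is zero. We conclude that
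\begin{equation}\label{eq:vol}
\vol\big((X\setminus E)/\Ga_E\big)\leq\int\phi^2\leq\frac{\vol(E_1/\Ga_E)}{8a^2(n-1)}\leq\frac{4}{n-1}\vol(E_1/\Ga_E).
\end{equation}

Suppose that $E'$ were another funnel. Its image in $X/\Ga_E$ is $E'/(\Ga_E\cap\Ga_{E'})$, which has infinite volume by Lemma \ref{lem:funnel}. This contradicts \eqref{eq:vol}. Hence $X\setminus E=C$ and $\Ga_E=\Ga$. Now \eqref{eq:vol} is the first inequality of Theorem \ref{thm:volume}, and Lemma \ref{lem:funnel} gives the second. \qed

\begin{remark}
A compact component of $\Om/\Ga$ gives a collar that is relatively compact modulo its stabilizer. So the extension of Theorem \ref{thm:burns} to $n=2$ is already proved. The next section deals with cusps and torsion.
\end{remark}

\section{Proof of Theorem \ref{thm:main}: Convex ends}\label{sec:ends}

Scale the metric so that the sectional curvatures are at most $-1$. From now on $C\subset X$ is the closed convex hull of $\La$, and $\overline X=X\cup\pa X$. We show that a convex end of the thick part produces a collar of finite volume.

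\subsection{Hulls and thin parts}

We use the following facts about pinched negative curvature; see \cite{Bow95}, and \cite{Bow93} for (B4).

\begin{itemize}
\item[(B1)] The projection $\pi$ extends to a continuous map $\overline X\to C\cup\La$ that is the identity on $\La$ and sends $\Om$ into $C$. In particular, $\pi\colon\Om\to C$ is proper. For $\xi\in\Om$ let $c_\xi$ be the unit speed ray from $\pi(\xi)$ to $\xi$. Then $\pi(c_\xi(t))=\pi(\xi)$, and $(\xi,t)\mapsto c_\xi(t)$ is an equivariant homeomorphism $\Om\times(0,\infty)\to X\setminus C$. Thus funnels correspond to components of $\Om$.
\item[(B2)] There is $D\geq1$ such that, for each $p\in\La$, every point of $C$ lies within distance $D$ of a geodesic $(p,\eta)$ with $\eta\in\La\setminus\{p\}$.
\item[(B3)] The set $T=\{x:\Ga_\eps(x)\text{ is infinite}\}$ is the disjoint union of the open sets
\[ T_G=\{x\in T:\Ga_\eps(x)\subset G\}, \]
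where $G$ runs over the maximal parabolic and maximal loxodromic subgroups of $\Ga$. This family is locally finite in $X$. A non-empty $T_G$ has stabilizer $G$, and it accumulates in $\pa X$ only at the limit points of $G$. If $G$ is loxodromic, then $\overline{T_G}/G$ is compact, the closure being taken in $X$. Every point of $\Om$ has a neighborhood in $\overline X$ that misses $T$.
\item[(B4)] A maximal parabolic subgroup is finitely generated and contains an element of infinite order. It preserves each horosphere centered at its fixed point.
\end{itemize}

The projections to the convex sets $\{r\leq s\}$ are $1$--Lipschitz and equivariant. So $d(c_\xi(t),\ga c_\xi(t))$ is non-decreasing in $t$ for each $\ga\in\Ga$. It follows that
\begin{equation}\label{eq:thick}
c_\xi(s)\notin T\quad\Longrightarrow\quad c_\xi(t)\notin T\ \text{ for all }t\geq s\geq 0.
\end{equation}

\subsection{The funnel of a convex end}

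\begin{lemma}\label{lem:end}
If $M_{\geq\eps}$ has a convex end, then there are a component $\Om_0$ of $\Om$ and a compact set $K\subset X$ such that $\pi(\Om_0)\subset T\cup\Ga K$.
\end{lemma}

\begin{proof}
There are a compact set $K'\subset X$ and an unbounded component of $(X\setminus(T\cup\Ga K'))/\Ga$ whose full preimage $U\subset X$ misses $C$. A connected subset of $X\setminus(T\cup\Ga K')$ that meets $U$ is contained in $U$. Put
\[ \Om_U=\{\xi\in\Om: c_\xi(t)\in U\text{ for all large }t\}. \]
Each $\xi\in\Om$ has an open neighborhood $V$ in $\overline X$ such that $V\cap X$ is connected and misses $T\cup\Ga K'$. Hence $\Om_U$ is open and closed in $\Om$.

We check that $\Om_U$ is non-empty. Let $R$ be an upper bound for $r$ on $K'$. Since $U/\Ga$ is unbounded, some point $c_\xi(s)\in U$ has distance more than $R$ from $\Ga K'$. The ray $c_\xi([s,\infty))$ then misses $\Ga K'$, and it misses $T$ by \eqref{eq:thick}. So it lies in $U$, and $\xi\in\Om_U$.

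Let $\Om_0$ be a component of $\Om$ contained in $\Om_U$, and let $K=\pi(K')$. Suppose that $\xi\in\Om_0$ and $\pi(\xi)\notin T\cup\Ga K$. Then the whole ray $c_\xi([0,\infty))$ misses $T\cup\Ga K'$, so it lies in $U$. This is impossible because $c_\xi(0)\in C$.
\end{proof}

\begin{lemma}\label{lem:cusps}
Let $\Om_0$ be as in Lemma \ref{lem:end}, and put $\Om'=\Ga\Om_0$. There are a compact set $K_0\subset X$ and pairwise non-conjugate maximal parabolic subgroups $G_1,\dots,G_m$, with $m\geq0$, such that:
\begin{enumerate}
\item $\pi(\Om')\subset\Ga K_0\cup\Ga T_{G_1}\cup\dots\cup\Ga T_{G_m}$;
\item for each $i$, the set $\pi(\Om')\cap T_{G_i}$ lies in a bounded neighborhood of the $G_i$--orbit of a ray ending at the fixed point of $G_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Enlarge $K$ so that it meets $\pi(\Om_0)$. Suppose that $T_G$ meets the connected set $\pi(\Om_0)$. Then either $T_G$ contains this set, or $\pa T_G$ meets it. Since $\pa T_G$ misses $T$, in both cases $\overline{T_G}$ meets $\Ga K$. By local finiteness this happens for only finitely many conjugacy classes of $G$. The loxodromic ones can be absorbed into a compact set $K_0$, by (B3). This proves (1).

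For (2), write $G=G_i$, let $p$ be its fixed point, and put
\[ O=\{\xi\in\Om':\pi(\xi)\in T_G\}. \]
This is an open, $G$--invariant subset of $\pa X$ that misses $\La$. Let $F$ be its frontier in $\pa X\setminus\{p\}$.

We first show that $F\subset GQ$ for a compact set $Q\subset\Om$. Let $\zeta\in F$. By (B1), $\pi(\zeta)$ is a limit of points of $T_G$. As $T_G$ accumulates at infinity only at $p$, we have $\zeta\notin\La$. Since $\Om'$ is closed in $\Om$, it follows that $\zeta\in\Om'\setminus O$. Therefore $\pi(\zeta)\in\pa T_G\cap\Ga K$. By local finiteness, the elements $\ga$ for which $\ga K$ meets $\overline{T_G}$ lie in finitely many cosets $G\ga_j$. We may take $Q=\Om\cap\pi^{-1}(\bigcup_j\ga_jK)$, which is compact by (B1).

Now let $\xi\in O$ and $z=\pi(\xi)$. The ray from $z$ to $p$ lies in $C$, so it makes an angle of at least $90^\circ$ with $c_\xi$. By comparison with the hyperbolic plane, $z$ lies within distance $1$ of the geodesic $(p,\xi)$. By (B2), $z$ also lies within distance $D$ of a geodesic $(p,\eta)$ with $\eta\in\La$. Project the closed ball of radius $D$ about $z$ to $\pa X\setminus\{p\}$ along the geodesics issuing from $p$. The image is connected, and it contains $\xi\in O$ and $\eta\notin O$. So it meets $F$. Hence $z$ lies within distance $D$ of $GY$, where
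\[ Y=\{y\in X: y\in(p,\zeta)\text{ for some }\zeta\in Q,\ \text{and } d(y,T_G)\leq D\}. \]

The set $Y$ does not accumulate at any point of $Q$, because $T_G$ does not. As $Q$ is compact, $Y$ is contained in a horoball centered at $p$. Thus $Y$ lies in a union of rays to $p$ whose initial points form a compact set. These rays all lie in a bounded neighborhood of any one of them, which proves (2).
\end{proof}

\begin{lemma}\label{lem:ray}
Let $c$ be a ray ending at a parabolic fixed point of $\Ga$. For every $R>0$, the image in $M$ of the $R$--neighborhood of $c$ has finite volume.
\end{lemma}

\begin{proof}
Let $\ga$ be an element of infinite order in the parabolic subgroup. It preserves horospheres, and the curvature is at most $-1$. So $d(c(t),\ga c(t))\leq Ae^{-t}$ for some constant $A$. For an integer $k\geq0$, the elements $\ga^i$ with $0\leq i\leq e^k$ therefore move $c(k)$ by at most $A$. Hence almost every point in the image of the ball $B(c(k),R+1)$ has at least $e^k$ preimages in $B(c(k),R+1+A)$. The volume of the larger ball is bounded independently of $k$, by the lower curvature bound. So the images of the smaller balls have volume $O(e^{-k})$, and we sum over $k$.
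\end{proof}

\subsection{Conclusion of the proof}

Let $E$ be the funnel corresponding to the component $\Om_0$ of Lemma \ref{lem:end}. The quotient $E_1/\Ga_E$ embeds in $M$, and $E_1$ lies in the unit neighborhood of $\pi(\Om_0)$. By Lemmas \ref{lem:cusps} and \ref{lem:ray}, $E_1/\Ga_E$ has finite volume. Theorem \ref{thm:volume} shows that $E=X\setminus C$ and that the unit neighborhood of the convex core has finite volume. By (B1), $\Om=\Om_0$ is connected. This finishes the proof when $\Ga$ is torsion-free.

For $X=\HC$ it remains to bound the orders of the finite subgroups. By Selberg's lemma, it suffices to show that $\Ga$ is finitely generated. In the notation of Lemma \ref{lem:cusps}, let $A_0$ be a bounded open set containing $K_0$, let $A_i=T_{G_i}$ for $1\leq i\leq m$, and let $A=A_0\cup\dots\cup A_m$. The translates of the open set $A$ cover the connected, $\Ga$--invariant set $\pi(\Om)$. So $\Ga$ is generated by the elements $\ga$ such that $\ga A_i$ meets $A_j$ for some $i$ and $j$. There are three cases.
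\begin{enumerate}
\item If $i=j=0$, there are finitely many such $\ga$.
\item If $i=0<j$, they lie in finitely many cosets of $G_j$, by local finiteness. The case $j=0<i$ gives the inverses of these elements.
\item If $i,j>0$, then $i=j$ and $\ga\in G_i$, by (B3).
\end{enumerate}
Each $G_i$ is finitely generated by (B4), and hence so is $\Ga$. \qed

\section{Proof of Corollary \ref{cor:CR}: Fillings}

The group $\Ga$ is discrete, since it acts properly discontinuously on $\Om_0$. For each $\xi\in\La$ there is a sequence of distinct elements of $\Ga$ that converges to $\xi$ on the complement of one point of $\pa X$. So $\Om_0$ misses $\La$. The set $\Om_0/\Ga$ is compact and open in $\Om/\Ga$, so $\Om_0$ is a component of $\Om$. Theorem \ref{thm:main} now shows that $\Ga$ is geometrically finite and $\Om=\Om_0$. For elementary $\Ga$ both statements are automatic.

By geometric finiteness \cite{Bow95}, $(X\cup\Om)/\Ga$ is the union of a compact set and finitely many disjoint closed cusp regions. Each of these is a neighborhood of the end of $(\overline X\setminus\{p\})/G$, for a maximal parabolic subgroup $G$ with fixed point $p$. Since $\Om/\Ga$ is compact, the cusp regions can be chosen disjoint from it. Hence each $G$ acts cocompactly on $\pa X\setminus\{p\}$, and we may take the cusp region to be the quotient of a horoball $B$.

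Such a cusp has a standard compactification \cite{HS,Mok}. The group $G$ has a finite index normal subgroup $G'$ that is a lattice in the Heisenberg group. The quotient $B/G'$ is a punctured disc bundle over an elliptic curve, and the action of $G/G'$ extends holomorphically over the zero section. Adding the quotients of these zero sections gives a compact normal complex surface with strictly pseudoconvex boundary $\Om/\Ga$. Its singular points lie in the interior, because $\Ga$ acts freely on $\Om$. Resolving them gives the required complex surface.

A CR $3$--manifold that bounds such a surface is embeddable \cite{Kohn}. Its contact structure is Stein fillable by Bogomolov--de Oliveira \cite{BdO}, and is therefore tight by the theorem of Eliashberg and Gromov \cite{Eliashberg}. \qed

\end{document}
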